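\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{fact}{Fact}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ch}[3]{(#1\,|\,#2,#3)}
\newcommand{\sh}[3]{[#1\,|\,#2,#3]}

\numberwithin{equation}{section}

\begin{document}

\title[Piercing intersecting convex sets by lines]{Piercing pairwise intersecting convex sets in $\R^3$ by lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that every finite family of pairwise intersecting convex sets in $\R^3$ can be pierced by a bounded number of lines. In particular, some line meets a fixed positive fraction of the sets, which confirms a conjecture going back to Mart\'inez-Sandoval, Rold\'an-Pensado, and Rubin. The same holds for families with no $k$ pairwise disjoint members, and for families in $\R^d$, $d\ge 3$, any $d-1$ of whose members intersect.

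The proof rests on {\it universality}. We choose a point in each pairwise intersection and determine how the segments between these points cross in a long homogeneous subfamily. The version of the problem with two families remains open.
\end{abstract}

\section{Introduction}\label{sec:introd}

By Helly's theorem, a finite family of convex sets in $\R^d$ has a common point as soon as any $d+1$ of its members have one. If we only know that any $d$ members intersect, then no bounded number of points pierces the family, as hyperplanes in general position show. Lines do better: projecting to $\R^{d-1}$ and applying Helly's theorem there, we find a line that meets all the sets. This paper is about the next case, when any $d-1$ members intersect. Its first instance concerns pairwise intersecting convex sets in $\R^3$, where projection only gives a transversal plane.

Mart\'inez-Sandoval, Rold\'an-Pensado, and Rubin~\cite{MRR} asked the following question. Suppose $\mathcal A$ and $\mathcal B$ are families of convex sets in $\R^3$, and every member of $\mathcal A$ meets every member of $\mathcal B$. Can one of the two families be pierced by a bounded number of lines? For $\mathcal A=\mathcal B$ the question is about a single pairwise intersecting family. In this case even the weaker statement that some line meets a positive fraction of the sets has, to our knowledge, remained a conjecture, see \cite{Bar} and the survey \cite{BK}.

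The closest earlier results restrict the shape or the position of the sets. B\'ar\'any~\cite{Bar} proved the conjecture for cylinders. B\'ar\'any, Dillon, P\'alv\"olgyi, and Varga~\cite{BDPV} settled the case of two families, each lying in parallel planes. For arbitrary convex sets, Montejano and Karasev~\cite{MK} showed that one of the families has a line transversal when $|\mathcal A|=|\mathcal B|=3$.

The usual route to a bounded piercing number is that of Alon and Kleitman~\cite{AK}: a fractional Helly theorem, then linear programming duality, then weak $\eps$-nets. It works for points and for hyperplanes~\cite{AKal}. It is not available for lines in space, since Cheong, Goaoc, and Holmsen~\cite{CGH} showed that weak $\eps$-nets of bounded size do not exist there.

We start instead from the idea of B\'ar\'any, Kalai, and P\'or~\cite{BKP} on universal sequences. One attaches to the short subsequences of a sequence of objects a {\sl type}, taken from a finite set. By Ramsey's theorem~\cite{Ramsey} some type occurs homogeneously in arbitrarily long sequences, and it suffices to understand these {\sl universal} types. In \cite{BKP} the objects are lines, and in $\R^3$ the type of a pair tells on which side one line passes the other. We apply the idea to points indexed by pairs, one point in each intersection of two sets. The lines to be compared are those spanned by two points of the same set.

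The paper is arranged as follows. The results are stated in Section~\ref{sec:results}. In Section~\ref{sec:systems} we define systems of points and their universal types, and state a Ramsey type theorem for them. In Section~\ref{sec:cross} we show that the plane projection of a universal system without triple points has the crossing pattern of the tangents to a parabola. With this pattern, eleven sets are enough to exhibit the line we are looking for (Section~\ref{sec:hit}). In Section~\ref{sec:fixed} a fixed point argument turns this into a bounded piercing number, and Section~\ref{sec:higher} deals with higher dimensions.

\section{Piercing by lines}\label{sec:results}

All convex sets in our families are nonempty. A family is {\sl pierced} by a set of lines if each of its members meets one of the lines.

\begin{theorem}\label{th:main}
For every $k\ge 2$ there is a number $c(k)$ such that every finite family of convex sets in $\R^3$ with no $k$ pairwise disjoint members can be pierced by $c(k)$ lines.
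\end{theorem}

\begin{corollary}
For every finite family $\F$ of pairwise intersecting convex sets in $\R^3$ there is a line that meets at least $|\F|/c(2)$ members of $\F$.\qed
\end{corollary}

\begin{theorem}\label{th:higher}
For every $d\ge 3$ there is a number $c'(d)$ with the following property. If any $d-1$ or fewer members of a finite family of convex sets in $\R^d$ have a common point, then the family can be pierced by $c'(d)$ lines.
\end{theorem}

For compact sets both theorems extend to infinite families, because the lines of projective space form a compact space. Our constants come from Ramsey's theorem and are very large.

Among generic flats of codimension two in $\R^d$, any $\lfloor d/2\rfloor$ have a common point, and no line meets more than $2d-2$. So Theorem~\ref{th:main} fails in $\R^4$, and the number $d-1$ in Theorem~\ref{th:higher} is best possible for $d=3$ and $d=4$. We do not know the best number for $d\ge 5$.

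Both theorems will be derived from the next one. Theorem~\ref{th:main} is its case $d=3$, $r=1$.

\begin{theorem}\label{th:flats}
For all $k\ge 2$ and $r\ge 1$ there is a number $c(k,r)$ with the following property. Let $E_1,\ldots,E_r$ be three-dimensional flats in $\R^d$, and let $\F$ be a finite family of convex sets in $\R^d$. Assume that among any $k$ members of $\F$ some two have a common point in $E_1\cup\ldots\cup E_r$. Then $\F$ can be pierced by $c(k,r)$ lines.
\end{theorem}

The proof is in Section~\ref{sec:fixed}. It needs the preparations of the next three sections.

\section{Systems of points and universality}\label{sec:systems}

A {\sl system} consists of a finite ordered set of indices and of a point $p_{ij}=p_{ji}\in\R^3$ for every two distinct indices $i,j$. We think of $p_{ij}$ as a common point of the $i$th and $j$th convex sets. Let $q_{ij}\in\R^2$ be the vertical projection of $p_{ij}$, and put
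\[
C_i=\conv\{q_{ij}: j\ne i\}.
\]
For distinct $i,a,b$, the {\sl chord} $\ch iab$ is the segment $p_{ia}p_{ib}$. Its {\sl shadow} $\sh iab$ is the segment $q_{ia}q_{ib}$, which lies in $C_i$.

A system is {\sl simple} if no three of the sets $C_i$ have a common point. An example is given by $q_{ij}=(t_i+t_j,t_it_j)$ with $t_1<t_2<\ldots$, where the $C_i$ are segments on tangents to a parabola.

In a simple system $q_{ia}\ne q_{ib}$, so each chord lies in a unique vertical plane. The points $q_{ab},q_{ac},q_{bc}$ are not collinear, as otherwise the middle one would lie in $C_a\cap C_b\cap C_c$. Hence $p_{ab},p_{ac},p_{bc}$ span a non-vertical plane, denoted by $T(a,b,c)$. It contains the three chords $\ch abc$, $\ch bac$, and $\ch cab$.

Let $A$ be a set of indices. The {\sl special lines} of $A$ are
\begin{itemize}
\item the lines spanned by the chords $\ch iab$ with $i,a,b\in A$, and
\item the intersections of a plane $T(a,b,c)$ with the vertical plane through a chord $\ch ixy$, where $a,b,c,i,x,y\in A$.
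\end{itemize}
A {\sl hit} is a triple $(j,A,B)$, where $A$ and $B$ are disjoint sets of indices not containing $j$, with $|A|\le 5$ and $|B|\le 4$, such that a special line of $A$ meets $\conv\{p_{jb}:b\in B\}$.

\begin{theorem}\label{th:hit}
There is a number $N_0$ such that every simple system with at least $N_0$ indices has a hit.
\end{theorem}

The disjointness of $A$ and $B$ will be essential in Section~\ref{sec:fixed}.

We now adapt the notion of universality from \cite{BKP}. Take an increasing $t$-tuple of indices, $t\le 8$, and consider the points whose two indices belong to it. The {\sl type} of the tuple records
\begin{itemize}
\item the orientation ($+$, $-$, or $0$) of every ordered triple of these points $q_{ij}$,
\item the orientation of every ordered quadruple of these points $p_{ij}$,
\item which pairs of their shadows meet.
\end{itemize}
Here indices are named by their positions in the tuple, so there are finitely many types. A system is {\sl homogeneous} if, for each $t\le 8$, all of its increasing $t$-tuples have the same type. The list of these types is the type of the system.

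Consider a class of systems that is closed under deleting indices and under renaming them in an order preserving way. A type is {\sl universal} for the class if the class contains homogeneous systems of this type, its {\sl realizations}, with any number of indices. By Ramsey's theorem, a class that contains arbitrarily large systems has a universal type.

Once a universal type is fixed, two rules apply, and we use them freely.
\begin{enumerate}
\item[(i)] A recorded property that holds for one choice of indices in one realization holds for all indices in the same relative order, in every realization.
\item[(ii)] When proving a recorded property, we may pass to a realization with additional indices, placed anywhere in the order.
\end{enumerate}

\section{The universal crossing pattern}\label{sec:cross}

We begin with an observation that holds in every simple system.

\begin{fact}\label{f:line}
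Let $m$ be the line spanned by $\sh icd$, and assume that $\sh icd$ meets $C_j$, where $j\notin\{i,c,d\}$. Then
\[
m\cap C_j\subset \sh icd\subset C_i,
\]
and $C_j\cap C_a$ is disjoint from $m$ for every $a\notin\{i,j\}$. If moreover $\sh icd$ meets $\sh jab$, where $a,b\ne i$, then $m$ strictly separates $C_j\cap C_a$ from $C_j\cap C_b$.
\end{fact}

{\bf Proof.} The interval $m\cap C_j$ meets $\sh icd$. It contains neither $q_{ic}$ nor $q_{id}$, because the system is simple. So it lies in $\sh icd$. A point of $C_j\cap C_a\cap m$ would therefore belong to $C_i$, $C_j$, and $C_a$. Finally, the convex sets $C_j\cap C_a$ and $C_j\cap C_b$ avoid $m$ and contain the two endpoints of $\sh jab$. If this segment meets $m$, then they lie on opposite sides of $m$.\qed

\medskip
In particular, if two shadows with six distinct indices meet, then they cross at a single point, interior to both. The next lemma says that such crossings occur where the example of the parabola predicts them.

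\begin{lemma}\label{l:cross}
Fix a universal type of a class of simple systems. If
\[
a<i<b<j,\qquad i<c<j<d,\qquad b\ne c,
\]
then $\sh icd$ meets $\sh jab$.
\end{lemma}

{\bf Proof.} We first find some crossing. The van Kampen--Flores theorem (see \cite{MatBU}) says that under every continuous map of the complete graph $K_5$ into the plane, the images of two vertex-disjoint edges meet. Take ten distinct indices $1,\ldots,5,1',\ldots,5'$. Map the vertex $i$ of $K_5$ to $q_{ii'}$, and the edge $ik$ to the path $\sh i{i'}k\cup\sh k{k'}i$. Two disjoint edges with intersecting images give six distinct indices $i,x,y,j,z,w$, in some unknown order, such that
\begin{equation}\label{eq:some}
\sh ixy \mbox{ meets } \sh jzw.
\end{equation}

Next we improve this crossing. Replace $j$ by five consecutive indices, all in the same position as $j$ relative to $i,x,y,z,w$. For each of these indices $s$, the shadow $\sh szw$ meets $\sh ixy$ in a point $u_s\in C_i\cap C_s$. The five points are distinct, as the system is simple. By the monotone subsequence theorem of Erd\H os and Szekeres~\cite{ES}, there are three of the five indices, which we call $j_1<j<j_2$, such that $u_j$ lies between $u_{j_1}$ and $u_{j_2}$.

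Let $m$ be the line spanned by $\sh jzw$. It contains $u_j$. By Fact~\ref{f:line} the convex sets $C_i\cap C_{j_1}$ and $C_i\cap C_{j_2}$ avoid $m$. They contain $u_{j_1}$ and $u_{j_2}$, so they lie on opposite sides of $m$. Thus $\sh i{j_1}{j_2}$ meets $m$, and by Fact~\ref{f:line} again,
\[
\sh i{j_1}{j_2}\mbox{ meets }\sh jzw.
\]

This is a statement of the form (\ref{eq:some}), in which $i$ is not between $j_1$ and $j_2$. Repeat the step with the roles of $i$ and $j$ exchanged. We obtain $i_1<i<i_2$ such that $\sh j{i_1}{i_2}$ meets $\sh i{j_1}{j_2}$, and one of the triples $i_1,i,i_2$ and $j_1,j,j_2$ entirely precedes the other. Exchanging names if necessary, we have proved the lemma for the order
\begin{equation}\label{eq:apart}
a<i<b<c<j<d.
\end{equation}

The remaining order is $a<i<c<b<j<d$. Add indices $e$ and $f$ with $i<e<c$ and $b<f<j$, and let $m$ now be the line spanned by $\sh icd$. The case (\ref{eq:apart}), applied to $a<i<e<c<j<d$, shows that $\sh icd$ meets $\sh jae$. So $m\cap C_j\subset\sh icd$, and $m$ strictly separates $q_{ja}$ from $q_{je}$. The same case, applied to $i<e<b<f<j<d$, gives a point $v\in C_e$ on $\sh jib$.

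Suppose that $\sh jeb$ meets $m$ in a point $u$. Then $u\in C_i$. In the (possibly degenerate) triangle $q_{ji}q_{je}q_{jb}\subset C_j$, the point $u$ lies on the side opposite to $q_{ji}$, and $v$ lies on the side opposite to $q_{je}$. Hence the segments $q_{ji}u\subset C_i$ and $q_{je}v\subset C_e$ meet. This gives a point of $C_i\cap C_e\cap C_j$, a contradiction.

So $q_{jb}$ and $q_{je}$ lie on the same side of $m$. Consequently $\sh jab$ meets $m$, and it does so in a point of $\sh icd$.\qed

\section{Proof of Theorem~\ref{th:hit}}\label{sec:hit}

Assume there are arbitrarily large simple systems without a hit. Deleting indices preserves both properties, so we can fix a universal type of this class.

We make two normalizations. Let $a<i<c<b<j<d$. By Lemma~\ref{l:cross} the shadows of $\ch icd$ and $\ch jab$ cross. The chords themselves are disjoint, since otherwise $(i,\{j,a,b\},\{c,d\})$ is a hit. So one of them passes above the other. Which one does is determined by the orientations of their endpoints in space and in the plane, hence by the type. After a reflection in a horizontal plane, if needed,
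\begin{equation}\label{eq:above}
\ch jab\mbox{ passes above }\ch icd\quad\mbox{whenever }a<i<c<b<j<d.
\end{equation}

For $a<i<b<j<c$, the type also determines whether $p_{ij}$ lies above, on, or below $T(a,b,c)$. Reversing the order of the indices and reflecting in a horizontal plane at the same time preserves our class and preserves (\ref{eq:above}). It exchanges above and below for $p_{ij}$. So we may assume in addition that
\begin{equation}\label{eq:below}
p_{ij}\mbox{ is on or below }T(a,b,c)\quad\mbox{whenever }a<i<b<j<c.
\end{equation}

Now take a realization with indices $1,\ldots,11$. Set
\[
\kappa=\ch{10}{1}{8},\qquad T=T(2,6,11),
\]
and let $V$ be the vertical plane through $\ch{4}{9}{11}$. We are going to show that the line $T\cap V$ gives a hit.

\begin{claim}\label{cl:sides}
The chord $\kappa$ passes above both $\ch{2}{6}{11}$ and $\ch{6}{2}{11}$.
\end{claim}

{\bf Proof.} By (\ref{eq:above}), $\kappa$ passes above $\ch{2}{6}{11}$ and above $\ch{6}{7}{11}$. Let $m$ be the line spanned by the shadow of $\kappa$. The first crossing shows that $m$ strictly separates $q_{2,6}$ from $q_{2,11}$. The points $q_{2,11}$ and $q_{6,11}$ lie on the same side of $m$, because $(1,2,8,10,11)$ and $(1,6,8,10,11)$ have the same type. So $\sh{6}{2}{11}$ meets $m$. The second crossing and Fact~\ref{f:line} show that $m\cap C_6$ lies in the shadow of $\kappa$. Thus the shadows of $\ch{6}{2}{11}$ and $\kappa$ cross.

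Suppose that $\kappa$ does not pass above $\ch{6}{2}{11}$, and put
\[
S=\conv\{p_{6,2},\,p_{6,7},\,p_{6,11}\}.
\]
In the vertical plane through $\kappa$, the set $S$ has a point below $\kappa$, on $\ch{6}{7}{11}$. It also has a point on or above $\kappa$, on $\ch{6}{2}{11}$. So the line spanned by $\kappa$ meets $S$, and $(6,\{1,8,10\},\{2,7,11\})$ is a hit, a contradiction.\qed

\medskip
Let $u\in C_{10}\cap C_2$ and $v\in C_{10}\cap C_6$ be the points of the plane over which the two crossings of Claim~\ref{cl:sides} take place. Both chords in the claim lie in $T$. Therefore the whole part of $\kappa$ over the segment $uv$ lies above $T$.

By Lemma~\ref{l:cross}, $\sh{4}{9}{11}$ meets $\sh{10}{2}{6}$. By Fact~\ref{f:line}, the line spanned by $\sh{4}{9}{11}$ then separates $u$ from $v$. It follows that $\kappa$ contains a point of $V$ above $T$.

By Lemma~\ref{l:cross} again, $\sh{4}{9}{11}$ meets $\sh{10}{3}{5}$, so the chord $\ch{10}{3}{5}$ meets $V$. By (\ref{eq:below}), its endpoints $p_{3,10}$ and $p_{5,10}$ are on or below $T$. So this chord contains a point of $V$ on or below $T$.

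The segment between these two points of $V$ meets the line $T\cap V$, and it lies in
\[
\conv\{p_{10,1},\,p_{10,3},\,p_{10,5},\,p_{10,8}\}.
\]
Thus $(10,\{2,4,6,9,11\},\{1,3,5,8\})$ is a hit. This contradiction proves the theorem.\qed

\medskip
{\bf Remark.} The flat triangle spanning $T$ has its sides in three sets of the family, and this is where we use that there is only one family. For two families $\mathcal A$ and $\mathcal B$ the triangle is replaced by a skew quadrilateral, as on the two rulings of a hyperboloid. Our proof does not cover that case.

\section{Proof of Theorem~\ref{th:flats}}\label{sec:fixed}

We use two standard results on finitely supported probability measures.
\begin{itemize}
\item The {\sl weak $\eps$-net theorem}~\cite{ABFK}: for such a measure in the plane, there is a set of points, of size bounded in terms of $\eps$, that meets every convex set of measure at least $\eps$.
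\item The {\sl $\eps$-net theorem}~\cite{HW}: for such a measure on the ground set of a set system of VC-dimension $D$, there is a set, of size bounded in terms of $\eps$ and $D$, that meets every set of the system of measure at least $\eps$.
\end{itemize}
The second result will be applied to the lines of $\R^3$, with one set for each convex hull of at most four points, namely the set of lines meeting it. This relation between a line and four points is defined by a fixed semialgebraic formula, so the VC-dimension is bounded, see \cite[Chapter 10]{MatL}.

At most $k-1$ members of $\F$ avoid $E_1\cup\ldots\cup E_r$. We pierce them by one line each and delete them. Identify every $E_h$ with $\R^3$. For $K,K'\in\F$, equal or not, fix a point
\[
p_h(K,K')=p_h(K',K)\in K\cap K'\cap E_h
\]
whenever this set is nonempty. Let $C_h(K)\subset\R^2$ be the convex hull of the vertical projections of the points $p_h(K,K')$, $K'\in\F$.

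Let $A=(A_1,\ldots,A_5)$ and $B=(B_1,\ldots,B_4)$ be sequences of members of $\F$. We define three objects.
\begin{itemize}
\item $\mathcal P_h(A)$ is the set of lexicographic minima of the nonempty polygons $C_h(A_s)\cap C_h(A_t)$.
\item $\mathcal L_h(A)$ is the set of special lines formed in $E_h$ from the points $p_h(A_s,A_t)$. Each construction of Section~\ref{sec:systems} is used whenever the points it needs exist and it yields a line.
\item $S_h(K,B)\subset K$ is the convex hull of those points $p_h(K,B_t)$ that exist.
\end{itemize}
The first two sets have at most $M=5^7$ elements each. We say that $(A,B)$ {\sl catches} $K$ if, for some $h$,
\begin{enumerate}
\item[(a)] $C_h(K)$ contains a point of $\mathcal P_h(A)$, or
\item[(b)] $S_h(K,B)$ meets a line of $\mathcal L_h(A)$.
\end{enumerate}

\begin{claim}\label{cl:catch}
There is $N=N(k,r)$ such that every sequence of $N$ members of $\F$, repetitions allowed, has ten distinct positions whose terms form $K$, $A$, and $B$, with $(A,B)$ catching $K$.
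\end{claim}

{\bf Proof.} Colour a pair of positions by some $h$ such that the two terms have a common point in $E_h$, and by $0$ if there is no such $h$. No $k$ positions have all their pairs coloured $0$. For distinct terms this is the hypothesis, and two equal terms meet in some $E_h$. So for large $N$, Ramsey's theorem gives $\max(N_0,10)$ positions all of whose pairs have the same colour $h\ne0$. Denote their terms by $K_1,K_2,\ldots$.

Assume first that three of the polygons $C_h(K_i)$ have a common point. The lexicographic minimum of their intersection is the lexicographic minimum of the intersection of two of them. (Apply Helly's theorem to the three polygons and the convex set of all lexicographically smaller points.) It lies in the third polygon, and this gives (a).

Otherwise the system $p_{ij}=p_h(K_i,K_j)$ is simple, and Theorem~\ref{th:hit} gives (b). In both cases we complete $A$ and $B$ with unused positions.\qed

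\medskip
For a probability measure $\mu$ on $\F$, let $\Phi(K,\mu)$ be the probability that $(A,B)$ catches $K$ when the nine terms of $A$ and $B$ are drawn independently from $\mu$. Draw $N$ members independently from $\mu$. Claim~\ref{cl:catch} and the union bound over the choices of ten positions give
\begin{equation}\label{eq:average}
\sum_{K\in\F}\mu(K)\Phi(K,\mu)\ge\de:=N^{-10}\quad\mbox{for every }\mu.
\end{equation}

Linear programming duality would now produce a mixture of measures $\mu$, under which $A$ and $B$ need not be independent. We need a single $\mu$, and we find it with the map from Nash's proof of the existence of equilibria~\cite{Nash}.

\begin{claim}\label{cl:nash}
There is a measure $\mu$ such that $\Phi(K,\mu)\ge\de$ for every $K\in\F$.
\end{claim}

{\bf Proof.} Put $g_K(\mu)=\max\{0,\de-\Phi(K,\mu)\}$ and $g(\mu)=\sum_K g_K(\mu)$. Since $\Phi(K,\mu)$ is a polynomial in the weights of $\mu$, the formula
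\[
\mu'(K)=\frac{\mu(K)+g_K(\mu)}{1+g(\mu)}
\]
defines a continuous map of the simplex of probability measures on $\F$ to itself. By Brouwer's theorem it has a fixed point $\mu$. There $g_K(\mu)=\mu(K)g(\mu)$ for all $K$. If $g(\mu)>0$, then $\Phi(K,\mu)<\de$ for every $K$ in the support of $\mu$, contrary to (\ref{eq:average}). So $g(\mu)=0$.\qed

\medskip
Fix this $\mu$. Define a measure $\lambda_h$ on the plane and a measure $\nu_h$ on the lines of $E_h$ by
\[
\lambda_h(X)=\frac1M\,\mathbb E_A\,|X\cap\mathcal P_h(A)|,\qquad
\nu_h(Y)=\frac1M\,\mathbb E_A\,|Y\cap\mathcal L_h(A)|.
\]
They are finitely supported, and their total masses are at most one, so normalizing them can only increase the measure of a set. Put $\eps=\de/(2rM)$.

Let $K\in\F$. As $A$ and $B$ are independent, there is a fixed $B$ such that $(A,B)$ catches $K$ with probability at least $\de$ over the choice of $A$. For this $B$ and some $h$, one of the events (a) and (b) has probability at least $\de/(2r)$. Therefore
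\[
\lambda_h(C_h(K))\ge\eps\qquad\mbox{or}\qquad
\nu_h\{L: L\cap S_h(K,B)\ne\emptyset\}\ge\eps.
\]

For every $h$ take a weak $\eps$-net for $\lambda_h$ and an $\eps$-net for $\nu_h$. In the first case $K$ meets a vertical line of $E_h$ over a point of the weak net. In the second case $K$ meets a line of the $\eps$-net. The total number of these lines is bounded in terms of $k$ and $r$.\qed

\section{Proof of Theorem~\ref{th:higher}}\label{sec:higher}

We lower the dimension one step at a time by means of separating hyperplanes, a device that comes from \cite{MRR}. We also use the $(p,q)$-theorem of Alon and Kleitman~\cite{AK}: if among any $P$ members of a finite family of convex sets in $\R^d$ some $d+1$ have a common point, then the family can be pierced by a number of points bounded in terms of $P$ and $d$.

Choose a point in the intersection of every subfamily of at most $d-1$ members. Replace each member by the convex hull of the chosen points it contains. The hypothesis still holds, so we may assume that the family $\F$ consists of polytopes.

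For $m=d,d-1,\ldots,3$ we prove that either $\F$ can be pierced by boundedly many points, or there is a set $\mathcal E_m$ of boundedly many $m$-flats such that
\begin{equation}\label{eq:step}
\mbox{any $m-1$ or fewer members of $\F$ have a common point in }\textstyle\bigcup\mathcal E_m.
\end{equation}
Here all bounds depend only on $d$. For $m=d$ take $\mathcal E_d=\{\R^d\}$.

Assume that (\ref{eq:step}) holds for some $m\ge4$, and set $P=d\,|\mathcal E_m|+1$. If among any $P$ members of $\F$ some $d+1$ have a common point, then we are done by the $(p,q)$-theorem. Otherwise there is a subfamily $\mathcal G$ of $P$ members, no $d+1$ of which have a common point.

Take a flat $E\in\mathcal E_m$ and distinct $G_0,\ldots,G_d\in\mathcal G$. Each polytope $G_t\cap E$ is an intersection of finitely many closed halfspaces of $E$, and all these halfspaces together have empty intersection. By Helly's theorem, at most $m+1$ of them already have empty intersection. Select such halfspaces for every choice of $E$ and $G_0,\ldots,G_d$, and let $\mathcal E_{m-1}$ consist of their boundaries.

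Let $Z$ be the intersection of at most $m-2$ members of $\F$. By (\ref{eq:step}), $Z$ meets every $G\in\mathcal G$ within some flat of $\mathcal E_m$. By the choice of $P$, it meets $d+1$ of them within the same flat $E$. So the convex set $Z\cap E$ meets each of the halfspaces selected for this choice. It is not contained in all of them, since their intersection is empty. Hence it meets the boundary of one of them. This proves (\ref{eq:step}) for $m-1$.

If the process stops with boundedly many piercing points, draw a line through each. Otherwise we reach $m=3$, and Theorem~\ref{th:flats} with $k=2$ applies to the flats of $\mathcal E_3$.\qed

\end{document}
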